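\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\B}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bias}{\mathsf{Bias}}
\newcommand{\one}{\mathbf 1}
\newcommand{\up}{^{\uparrow}}

\title{Pseudorandom Generators for Non-Oblivious\\ Width-3 Branching Programs over Large Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit pseudorandom generator for general read-once branching programs of width $3$. The order of the variables is unknown, vertices in the same layer may query different variables, and each vertex may branch on an arbitrary function of an unknown set of $b$ bits. For $n$ variables and error $\eps\ge 1/n$, the seed length is
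\[
O\big(b+\log n\cdot(\log\log n)^2+\log n\cdot\log(1/\eps)\big).
\]
Meka, Reingold and Tal \cite{MRT} obtained such a bound, with a higher power of $\log\log n$, for oblivious programs that read one bit at a time in a known order. We remove all three hypotheses. In an unknown order their seed length was polynomial in $1/\eps$. For non-oblivious programs, and for $b\ge2$, published generators need $\Omega(\log^2n)$ bits even at constant error.

The generator is a sequence of pseudorandom restrictions whose costs decrease harmonically. The main step shows that, after averaging over the live variables, a restricted width-$3$ program is close to a function of few layers.

As an application, we get seed length $\tilde O(\log n)+O(\log n\log(1/\eps))$ for unordered programs of width $4$ whose runs of permutation layers have polylogarithmic length.
\end{abstract}

\section{Introduction}

Pseudorandom generators for read-once branching programs are the basic black-box tool for saving randomness in small-space computation. Most work concerns programs that read one bit per layer in a fixed order. We study the following more general model.

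\begin{definition}
A {\sf $(w,b)$-program} on $n$ variables has vertex sets $V_0,\dots,V_m$ of size at most $w$, where $m\le n$. It has a start vertex in $V_0$ and a set of accepting vertices in $V_m$. Each $u\in V_{i-1}$ {\sf queries} a set $X_u\subseteq[n]$ of at most $b$ variables, and moves to a vertex of $V_i$ given by an arbitrary function of their values. There is an edge from $u$ to each vertex to which it can move. Distinct vertices on a directed path must query disjoint sets. We identify the program with the function $f:\B^n\to\B$ indicating acceptance.
\end{definition}

We call the transition from $V_{i-1}$ to $V_i$ {\sf layer} $i$. A program is {\sf oblivious} if all vertices of each $V_i$ query the same set. An {\sf unordered ROBP} is an oblivious program with $b=1$, and it is {\sf ordered} if layer $i$ queries $x_i$.

\begin{definition}
A map $G:\B^r\to\B^n$ {\sf $\eps$-fools} $f$ if $|\E_y f(G(y))-\E_x f(x)|\le\eps$ for uniform $x$ and $y$. We call $G$ a {\sf pseudorandom generator (PRG)} with {\sf seed length} $r$. It is {\sf log-space explicit} if it can be computed in space $O(\log n)$ from a read-only seed.
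\end{definition}

Nisan's generator \cite{Nisan} fools ordered ROBPs of constant width with seed length $O(\log n\cdot\log(n/\eps))$. For width $3$, Meka, Reingold and Tal \cite{MRT} reduced this to%
\footnote{We write $\tilde O(t)$ for $t\cdot(\log t)^{O(1)}$.}
\[
\tilde O(\log(n/\eps))+O(\log n\cdot\log(1/\eps)).
\]
Their theorem has three hypotheses besides the width, and much less is known when any one of them is dropped.

\begin{itemize}
\item \emph{The order is known.} For unordered ROBPs of width $3$, the bound of \cite{MRT} has $\mathrm{poly}(1/\eps)$ in place of $\log(1/\eps)$. For small $\eps$ it is better to use the generator of Forbes and Kelley \cite{FK}, with seed length $\tilde O(\log n\cdot\log(n/\eps))$.
\item \emph{The program is oblivious.} For $(3,1)$-programs, \v S\'ima and \v Z\'ak \cite{SZ} gave a polynomial-size hitting set for acceptance probability above $5/6$. The best PRG we know of is due to Chen, Lyu, Tal and Wu \cite{CLTW}, who extended the analysis of \cite{FK}. It has seed length $\tilde O(\log^2n)$.
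\item \emph{One bit is read at a time.} For the alphabet $\B^b$ and a known order, the INW generator \cite{INW} has seed length $O(b+\log n\cdot\log(n/\eps))$. When the blocks of $b$ bits are unknown, nearly optimal generators exist for product tests \cite{Lee} and for block products over commutative groups and certain $2$-groups \cite{LV}. These results do not cover products over $S_3$, which have width $3$. See \cite{CCDKT} for the role of the alphabet in attempts to improve Nisan's generator.
\end{itemize}

Later improvements in the error for ordered width-$3$ ROBPs use signed weights \cite{CHLTW} or are conditional \cite{DH}. A recent account of the area is in \cite{CDG}.

Our main result removes the three hypotheses together.

\begin{thm}[Main Theorem]\label{thm:main}
For all $1\le b\le n$ and $1/n\le\eps\le1/2$, there is a log-space explicit PRG that $\eps$-fools every $(3,b)$-program on $n$ variables, with seed length
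\[
O\big(b+\log n\cdot(\log\log n)^2+\log n\cdot\log(1/\eps)\big).
\]
\end{thm}

The range $\eps\ge1/n$ contains every error for which \cite{MRT} improves on \cite{Nisan}. For smaller errors one may apply the theorem with $\lceil1/\eps\rceil$ in place of $n$. Even for ordered ROBPs the theorem lowers the power of $\log\log n$, which is eight in the argument of \cite{MRT}.

Allowing large $b$ also lets us handle some wider programs. Call a layer {\sf colliding} if, on some input, it sends two vertices to the same vertex.

\begin{thm}\label{thm:wide}
Fix $w$, and let $2\le\ell\le n$ and $1/n\le\eps\le1/2$. There is a log-space explicit PRG with seed length $O(\log n\cdot(\log\log n\cdot\log(\ell\log n)+\log(1/\eps)))$ that $\eps$-fools
\begin{enumerate}
\item unordered ROBPs of width $w$ in which, among any $\ell$ consecutive sets $V_i$, one has at most three reachable vertices;
\item unordered ROBPs of width $4$ with a colliding layer among any $\ell$ consecutive layers.
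\end{enumerate}
\end{thm}

The first class was treated in \cite{MRT}, with nearly optimal error, when ``three'' is replaced by ``two''.

For $\eps\le1/4$, any PRG for $(3,b)$-programs needs $\Omega(b+\log n)$ bits, since the class contains all functions of $b$ bits and all parities. So Theorem~\ref{thm:main} is optimal in $b$, and at constant error it is optimal in $n$ up to the factor $(\log\log n)^2$. We do not reach the ideal bound $O(b+\log(n/\eps))$. The term $\log n\cdot\log(1/\eps)$ remains, already for the products over $S_3$ singled out in \cite{LV}. Nor does our argument handle all programs of width $4$.

\subsection{The iterated restrictions framework}

We follow the approach of Ajtai and Wigderson \cite{AW} and Gopalan et al.\ \cite{GMRTV}, in the form used by Forbes and Kelley \cite{FK}. The output is
\begin{equation}\label{eq:gen}
D_1\oplus\Big(T_1\wedge\big(D_2\oplus(T_2\wedge\cdots(D_r\oplus(T_r\wedge0^n))\cdots)\big)\Big),
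\end{equation}
where the strings $D_j,T_j$ are independent and have small bias. Step $j$ fixes about half of the remaining variables and leaves those in $T_j$ live. It suffices that each step nearly preserves the acceptance probability when the live variables are uniform.

There are $\Theta(\log n)$ steps, and in \cite{FK} each costs $\tilde O(\log n)$ bits. In \cite{MRT} the restrictions stop early and a different generator fills in the rest. We continue to the end, and show that the later steps can be much cheaper.

\section{Proof Overview}

\subsection{Removing non-obliviousness}
In width $3$, after useless queries are deleted, every variable is queried in at most two layers. We then give each layer a private copy of its variables, obtaining an oblivious program called the \emph{lift}. The read-once property implies that averaging over the live variables gives the same answer in the program and in its lift. We can therefore argue about structure in the lift. The bound of two layers per variable leaves enough independence for tail bounds.

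\subsection{Simplification under pseudorandom restrictions}
A colliding layer with no live variables is a \emph{wall}. At most two states are reachable just after a wall, and the walls cut the program into \emph{segments}. As in \cite{MRT}, progress is measured inside the segments. A program is \emph{$a$-simple} if each layer has at most $a$ live variables, and the colliding layers of each segment have at most $a$ live variables in total.

An initial sequence of expensive steps makes the program $\mathrm{polylog}(n)$-simple. This part adapts arguments of \cite{GMRTV,MRT}. After $O(\log\log n)+j$ further steps, a union bound shows that the \emph{entire} program is $O(1+\log(n)/j)$-simple. Thus no approximation has to be carried from one step to the next.

\subsection{A cheap restriction for simple programs}
We prove that a step on an $a$-simple program, with error $2^{-t}$, costs only $O((a+t)\log(2a)+\log\log n)$ bits. Summing this over $a\approx\log(n)/j$ gives the theorem.

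The analysis of \cite{FK}, extended to non-oblivious programs in \cite{CLTW}, depends on $n$ in two ways: through the Fourier growth and through the number of layers. We remove both.

For the Fourier growth, we reduce blocks to single bits by a random substitution. We then cut the program at its walls, following Steinke, Vadhan and Wan \cite{SVW} and the width-$2$ analysis of \cite{BDVY}.

For the number of layers, we show that only $2^{O(a+t)}$ layers matter after averaging. If many segments can merge the two states at a wall, then the program forgets its past, as in \cite{MRT}. A segment that cannot merge them computes a product of signs, whatever the alphabet. What remains consists of few group products. Each splits into few single layers and few intervals whose product is nearly uniform on its range. This last idea is related to the study of group products in \cite{KNP}.

\subsection{Organization}
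Section~\ref{sec:prelim} collects the tools we use. Section~\ref{sec:lift} defines the lift, and Section~\ref{sec:fourier} bounds its Fourier growth. Section~\ref{sec:step} analyzes one step. Section~\ref{sec:prg} proves Theorems~\ref{thm:main} and~\ref{thm:wide}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $n$ is larger than a suitable constant. We write $\E g$ for the uniform average of $g$, and identify strings in $\B^n$ with subsets of $[n]$.

\subsection{Fourier analysis}
Write $g=\sum_S\hat g(S)\chi_S$, where $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$. Let $g^{<k}$ be the part of degree less than $k$. For $0<\beta\le1$ define the norm
\[
L_\beta(g)=\sum_S\beta^{|S|}|\hat g(S)|.
\]
We have $L_\beta(gh)\le L_\beta(g)L_\beta(h)$ if $g$ and $h$ depend on disjoint variables, or if $\beta=1$. A conjunction of literals has $L_1$ equal to $1$.

We use two known bounds. Here $h$ is a $\B$-valued ordered ROBP of width $w$ and length at most $n$, and $k\ge1$.

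\begin{theorem}[\cite{CHRT}]\label{thm:chrt}
$\sum_{|S|=k}|\hat h(S)|\le O(\log n)^{wk}$.
\end{theorem}

\begin{theorem}[\cite{LPV}]\label{thm:lpv}
If $h$ is regular, and in particular if all its transition maps are permutations, then $\sum_{|S|=k}|\hat h(S)|\le(w-1)^k\,\E h$.
\end{theorem}

\subsection{Small-biased distributions}
A random string $Y\in\B^n$ is {\sf $K$-pseudorandom} if $|\E\chi_S(Y)|\le2^{-K}$ whenever $1\le|S|\le K$. Such a string can be sampled from $O(K+\log\log n)$ bits \cite{NN,AGHP}, in space $O(\log n)$. (For $K>\log n$, take the XOR of $\lceil K/\log n\rceil$ independent $1/n$-biased strings.) The concatenation of two independent $K$-pseudorandom strings is $K$-pseudorandom.

If $\deg g\le K$, then
\begin{equation}\label{eq:fool}
|\E g(Y)-\E g|\le2^{-K}L_1(g).
\end{equation}
In particular, for $2\le|S|\le K$,
\begin{equation}\label{eq:survive}
\max\{\Pr[S\subseteq Y],\ \Pr[S\cap Y=\emptyset]\}\le2^{1-|S|}\le2^{-|S|/2}.
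\end{equation}
We also need a standard moment bound.

\begin{lemma}\label{lem:tail}
Consider $r$ conjunctions on pairwise disjoint sets of at most $d$ variables. Let $q\ge2$ be even, and suppose $\mu=r2^{-d}\ge q$. If $Y$ is $K$-pseudorandom with $K\ge q(d+\log(2r))$, then $Y$ satisfies fewer than $\mu/2$ of them with probability at most $(33q/\mu)^{q/2}$.
\end{lemma}
\begin{proof}
Let $Z$ count the satisfied conjunctions, and let $\nu\ge\mu$ be its uniform mean. Expand $(Z-\nu)^q$ in the centered indicators. Under the uniform distribution, a term vanishes unless each index in it occurs at least twice. There are at most $j^q/j!\le e^jq^{q-j}$ partitions of $[q]$ into $j$ parts. Hence
\[
\E(Z-\nu)^q\le\sum_{j=1}^{q/2}e^jq^{q-j}\nu^j\le2(eq\nu)^{q/2}.
\]
The polynomial $(Z-\nu)^q$ has degree at most $qd$ and $L_1$ at most $(2r)^q$. By \eqref{eq:fool}, passing to $Y$ adds at most $1$ to its mean. Markov's inequality gives the bound $3(4eq/\nu)^{q/2}\le(33q/\mu)^{q/2}$.
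\end{proof}

\subsection{Restrictions}
For a set $T$ of live variables, define
\[
\Bias_Tg(D)=\E_x\,g(D\oplus(T\wedge x))=\sum_{S\cap T=\emptyset}\hat g(S)\chi_S(D).
\]
This operator is multiplicative on functions of disjoint variables.

A {\sf $K$-step} draws independent $K$-pseudorandom strings $T,D$ and replaces $g$ by $x\mapsto g(D\oplus(T\wedge x))$. Its {\sf error} on $g$ is $|\E_{T,D}\Bias_Tg(D)-\E g|$. Applied to a program, a step keeps all vertices, replaces $X_u$ by $X_u\cap T$, and creates no new edges. The result is therefore again read-once.

\section{From non-oblivious programs to oblivious programs}\label{sec:lift}

This section sets up the two devices that handle non-obliviousness. Write $X_i=\bigcup_{u\in V_{i-1}}X_u$ for the variables of layer $i$. An assignment to $X_i$ determines a map $V_{i-1}\to V_i$.

\subsection{A normal form}
A width-$3$ program is {\sf normal} if every $V_i$ is a copy of $[3]$ and every variable lies in $X_i$ for at most two layers $i$. Steps preserve normality.

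\begin{lemma}\label{lem:normal}
Every $(3,b)$-program is equivalent to a normal $(3,b)$-program.
\end{lemma}
\begin{proof}
Repeat two operations for as long as possible. First, delete any vertex that is unreachable from the start. Second, if $X_u\ne\emptyset$ and $u$ has only one descendant in some later $V_j$, make $X_u$ empty and keep just one outgoing edge of $u$. Every computation through $u$ still reaches that descendant. So both operations preserve the function and the read-once property, and the process terminates.

Suppose that $u_1,u_2,u_3$, in strictly increasing layers, now query a common variable. None is a descendant of another. Let $u_2\in V_j$. Since $u_1$ has at least two descendants in $V_j$, every vertex of $V_j$ is either $u_2$ or a descendant of $u_1$. But $u_3$ is reachable, so it is a descendant of $u_1$ or of $u_2$. This is a contradiction.

Finally, pad each $V_i$ with unreachable vertices that query nothing.
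\end{proof}

\subsection{The lift}
The {\sf lift} $f\up$ of a program $f$ is the oblivious program in which layer $i$ reads a private copy $y_i$ of the variables $X_i$. For $T,D\in\B^n$, let $T\up,D\up$ give each copy the value of its original.

Let $P_i[u,v](x)$ indicate that $u\in V_{i-1}$ moves to $v\in V_i$. For a set $J$ of layers, put $P_i^J=P_i$ if $i\in J$, and $P_i^J=\E P_i$ otherwise. For $v\in V_j$ define
\begin{equation}\label{eq:paths}
F_v^J=\sum_{v_0\to\cdots\to v_j=v}\ \prod_{i=1}^jP_i^J[v_{i-1},v_i],
\end{equation}
where the sum is over directed paths from the start. Let $f^J$ be the sum of $F_v^J$ over accepting $v$. Thus $f^J$ is the acceptance probability when the layers outside $J$ use fresh randomness. If $J$ contains all layers, then $f^J=f$. Let $F_v\up$ indicate that the lift reaches $v$.

\begin{lemma}\label{lem:lift}
For every program $f$ and set $J$ of layers:
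\begin{enumerate}
\item $\Bias_Tf^J(D)$ is the average of $\Bias_{T\up}f\up(D')$ over all $D'$ that agree with $D\up$ on the layers in $J$. In particular, $\E f^J=\E f$.
\item $L_\beta(F_v^J)\le L_\beta(F_v\up)$ for all $v$ and $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The factors in each product in \eqref{eq:paths} depend on disjoint variables. So $\Bias_T$ can be applied to each factor separately, just as in the lift. This proves the first item; take $T=[n]$ for its last assertion.

The same path expansion shows that no monomial of $F_v\up$ contains two copies of one variable. We obtain $F_v^J$ by deleting the monomials that involve a layer outside $J$ and then identifying copies. No degree changes, so the triangle inequality proves the second item.
\end{proof}

\subsection{Walls and segments}
In a normal program, a layer that is not colliding always applies a permutation in $S_3$. We call it a {\sf permutation layer}.

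\begin{definition}
A {\sf wall} is a colliding layer $i$ with $X_i=\emptyset$. The walls split the other layers into {\sf segments}, possibly empty. The {\sf load} of a segment is the union of $X_i$ over its colliding layers. For an integer $a\ge1$, a normal program is {\sf $a$-simple} if every $X_i$ and every load has size at most $a$.
\end{definition}

In an $a$-simple program, the colliding layers of a segment satisfy $\sum|X_i|\le2a$, and each has $X_i\ne\emptyset$. A segment therefore consists of at most $2a$ colliding layers and at most $2a+1$ runs of permutation layers.

Under a step, walls remain walls and permutation layers remain permutation layers. Hence each new segment lies in an old one, and its load lies in the surviving part of the old load.

\section{Fourier growth of the lift}\label{sec:fourier}

We prove one bound for all programs and a second, independent of $n$, for simple programs. Both rest on a reduction to one bit per layer.

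\begin{lemma}\label{lem:bits}
Let $g$ be an oblivious program whose layers read at most $a$ bits each. There is a random ordered ROBP $h$ of the same width and length, using only transition maps of $g$, such that $\E_h\E h=\E g$ and
\[
L_{\theta/(2a)}(g)\le\E_hL_\theta(h)\qquad(0<\theta\le1).
\]
\end{lemma}
\begin{proof}
Independently for each layer $i$, choose a subset $S_i$ of its variables. Give each nonempty $S$ probability $(2a)^{-|S|}$, and give the remaining probability to $\emptyset$. This is possible because $(1+1/(2a))^a-1<1$. If $S_i\neq\emptyset$, choose inputs $y_i^0,y_i^1$ uniformly subject to $\chi_{S_i}(y_i^c)=(-1)^c$. Otherwise choose both uniformly. Put $h(c_1,\dots,c_m)=g(y_1^{c_1},\dots,y_m^{c_m})$. Then $\E_h\E h=\E g$.

Condition on the sets $S_i$. If $S_i\ne\emptyset$ for all $i\in I$, the expectation of $\hat h(I)$ is $\hat g(\bigcup_{i\in I}S_i)$. Hence
\[
\E_h|\hat h(I)|\ge\sum_S(2a)^{-|S|}|\hat g(S)|,
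\]
where $S$ ranges over the sets that meet exactly the layers in $I$. Multiply by $\theta^{|I|}\ge\theta^{|S|}$ and sum over $I$.
\end{proof}

A layer of the lift of a $(w,b)$-program reads at most $wb$ bits. Theorem~\ref{thm:chrt} therefore gives the following.

\begin{corollary}\label{cor:general}
In a $(w,b)$-program, $L_\beta(F_v\up)\le2$ for every $v$, where $1/\beta=wb\cdot O(\log n)^w$.
\end{corollary}

\begin{lemma}\label{lem:simple}
In an $a$-simple program, $L_\beta(F_v\up)\le4$ for every $v$, where $\beta=1/(250a^2)$.
\end{lemma}
\begin{proof}
We work in the lift. Let $E$ be the event that a run of permutation layers has a given product. It is computed by a permutation program on the six states $S_3$. Lemma~\ref{lem:bits} and Theorem~\ref{thm:lpv} give
\[
L_\beta(\one_E)\le\Pr[E]/(1-10a\beta).
\]
The same bound holds for an event $E$ depending on one layer, since then $L_\beta(\one_E)\le(1+\beta)^a\Pr[E]$.

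Now let $E$ be determined by the composite map of an interval inside a segment. Then $E$ is a disjoint union of intersections of at most $5a$ independent events of these two kinds. Since $(1-10a\beta)^{5a}\ge4/5$,
\begin{equation}\label{eq:relative}
L_\beta(\one_E)\le\tfrac54\Pr[E],\qquad\text{and so}\qquad L_\beta(\one_E-\Pr[E])\le\tfrac14\Pr[E].
\end{equation}

For each wall, choose two states that include its image and label them $\pm1$. Let $z_j$ be the label of the state reached after the $j$-th wall. Then $L_\beta(z_1)\le5/4$. For $j>1$ we have $z_j=\lambda z_{j-1}+\kappa$, where $(\lambda,\kappa)\in\{(\pm1,0),(0,\pm1)\}$ is determined by the segment between the two walls.

Let $E_0$ be the event $\lambda=0$, and let $E_1$ be the less likely of $\lambda=1$ and $\lambda=-1$. Write $p_0,p_1$ for their probabilities. Then $\lambda=\pm(1-\one_{E_0}-2\cdot\one_{E_1})$ and $p_0+2p_1\le1$. By \eqref{eq:relative},
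\[
L_\beta(\lambda)\le1-\tfrac34(p_0+2p_1)\le1-\tfrac34p_0,\qquad L_\beta(\kappa)\le\tfrac54p_0.
\]
Since $\lambda$ and $z_{j-1}$ depend on disjoint copies, induction gives $L_\beta(z_j)\le5/3$ for all $j$.

If no wall precedes $v$, the lemma follows from \eqref{eq:relative}. Otherwise, let the $j$-th wall be the last one before $v$. Then $F_v\up=\frac{1+z_j}2\one_{E_+}+\frac{1-z_j}2\one_{E_-}$ for events $E_\pm$ in the next segment. So $L_\beta(F_v\up)\le2\cdot\frac43\cdot\frac54<4$.
\end{proof}

\section{Pseudorandom restrictions}\label{sec:step}

The main result of this section is that a step on a simple program needs a value of $K$ that does not depend on $n$.

\begin{theorem}\label{thm:cheap}
There is a constant $C_0$ such that the following holds. Let $f$ be $a$-simple and let $s\ge\max\{a,6\}$ be an integer. If $K\ge C_0s\log(2a)$, then a $K$-step has error at most $2^{-s}$ on $f$.
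\end{theorem}

We first bound the error in terms of the number of layers. We then show that few layers matter.

\subsection{The Forbes--Kelley decomposition}
The next lemma is the argument of \cite{FK,CLTW}, adapted to our model.

\begin{lemma}\label{lem:fk}
Let $f$ be a $(w,b)$-program with $L_\beta(F_v\up)\le4$ for all $v$. Let $J$ contain at most $N$ layers, where $N\ge1$, and let $k\ge4$ be an integer. If $K\ge2k\log(2/\beta)+2b$, then a $K$-step has error at most $3w^2N2^{-k/2}$ on $f^J$.
\end{lemma}
\begin{proof}
Let $A_v(x)\in[0,1]$ be the acceptance probability from $v$ under the matrices $P_i^J$. Put $Q_v=(F_v^J)^{<k}$, and for $v\in V_i$ with $i\ge1$ put
\[
H_v=\sum_{u\in V_{i-1}}Q_uP_i^J[u,v]-Q_v.
\]
The functions $F_u^J$ and $P_i^J[u,v]$ depend on disjoint variables. So $Q_v$ is exactly the part of the displayed sum of degree less than $k$. Thus all monomials of $H_v$ have degree in $[k,k+b)$, and $H_v=0$ if $i\notin J$. Also
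\[
\sum_{u\in V_{i-1}}Q_uA_u-\sum_{v\in V_i}Q_vA_v=\sum_{v\in V_i}H_vA_v.
\]
Summing over $i$ gives $f^J=(f^J)^{<k}+\sum_vH_vA_v$.

By Lemma~\ref{lem:lift}, both $(f^J)^{<k}$ and each $H_v$ have $L_1$ at most $\Lambda=4w\beta^{-k}2^b$. The choice of $K$ gives $2^{-K}\Lambda^2\le w^22^{-k}$. By \eqref{eq:fool}, the error on $(f^J)^{<k}$ is at most $w^22^{-k}$.

The function $H_v$ depends only on variables queried by proper ancestors of $v$. The function $A_v$ depends only on variables queried by $v$ and its descendants. These sets are disjoint, so $\E[H_vA_v]=0$ and $|\Bias_T(H_vA_v)|\le|\Bias_TH_v|$. By Parseval, $\|H_v\|_2\le\sum_u\|Q_u\|_2\le w$. Using \eqref{eq:fool} and \eqref{eq:survive},
\[
\E_{T,D}\big(\Bias_TH_v(D)\big)^2\le\sum_S\hat H_v(S)^2\Pr[S\cap T=\emptyset]+2^{-K}\Lambda^2\le3w^22^{-k}.
\]
So each of the at most $wN$ nonzero terms has error at most $2w2^{-k/2}$.
\end{proof}

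Taking all layers and $k=\lceil8\log n\rceil$, and using Corollary~\ref{cor:general}, we get a step that works for every program.

\begin{corollary}\label{cor:expensive}
For each fixed $w$ there is a constant $C_w$ such that, if $K\ge C_w(b+\log n\cdot\log(b+\log n))$, a $K$-step has error $O(n^{-3})$ on every $(w,b)$-program.
\end{corollary}

\subsection{Group products and segments}
In this subsection we work in the lift of an $a$-simple program.

A {\sf group product} is an interval $I$ of layers in which layer $i$ computes an element $g_i(y_i)\in S_3$. Let $R(I)$ be the set of possible values of the product. If $I'$ is a subinterval, fixing the other layers places a two-sided translate of $R(I')$ inside $R(I)$. So $|R(I')|\le|R(I)|$.

\begin{claim}\label{cl:key}
A group product $I$ has at most five {\sf key layers} with the following property. However the other layers are fixed, every element of $R(I)$ is attained by some input to the key layers.
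\end{claim}
\begin{proof}
Let $R_i$ be the range of the first $i$ layers, so $R_i=\bigcup_yg_i(y)R_{i-1}$. Call layer $i$ key if $|R_i|>|R_{i-1}|$. This happens at most five times. For any other layer, $g_i(y)R_{i-1}=R_i$ for every $y$. By induction, fixing these layers leaves all of $R_i$ attainable.
\end{proof}

Fix an integer $M\ge2$. Call $I$ {\sf saturated} if it contains $M$ disjoint subintervals $I'$ with $|R(I')|=|R(I)|$.

\begin{claim}\label{cl:split}
A group product can be partitioned into at most $(2M)^5$ intervals, each of which is a single layer, has a constant product, or is saturated.
\end{claim}
\begin{proof}
We prove the bound $(2M)^{r-1}$ by induction on $r=|R(I)|$. We may assume that $r>1$ and that $I$ is not saturated. Repeatedly remove the shortest prefix whose range has size $r$. This can be done fewer than $M$ times. Each removed prefix is an interval of smaller range followed by one layer, and the remainder also has smaller range. The number of parts is at most $M(2M)^{r-2}+M\le(2M)^{r-1}$.
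\end{proof}

Consider a segment between two walls. Call it {\sf merging} if, on some input, the composite of the left wall, the segment and the right wall is a constant map. Otherwise call it {\sf safe}.

\begin{claim}\label{cl:merge}
A merging segment has a set of layers, reading at most $7a$ copies in total, with the following property. However the other layers are fixed, some input to these layers makes the composite constant.
\end{claim}
\begin{proof}
Take an input $y$ that makes the composite constant. List the layers that apply a non-bijective map on $y$, including both walls. For some consecutive entries $i<j$ of this list, the composite over $[i,j]$ is constant. Otherwise, induction along the list would show that the image after each entry is the full image of that entry, and has size two.

Fix all colliding layers of the segment as in $y$. The layers strictly between $i$ and $j$ then form a group product. By Claim~\ref{cl:key}, its key layers can always give it the value it has on $y$. The colliding layers read at most $2a$ copies, and the key layers read at most $5a$.
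\end{proof}

Both walls of a safe segment have images of size two, which we label $\pm1$ as before.

\begin{claim}\label{cl:safe}
A safe segment, together with its right wall, multiplies the label by a product $\prod_i\sigma_i(y_i)$ of signs, one for each layer.
\end{claim}
\begin{proof}
Follow the two trajectories that start in the image of the left wall. They never meet. At each time we choose a \emph{pivot}: a state that is occupied by one of the trajectories on every input.

Just after either wall, take the state labeled $+1$. At any other time, run the remaining layers on zeros through the right wall. This map merges some pair of states. Since the segment is safe, the two trajectories never occupy that pair. Take the third state as the pivot.

Let $\sigma_i(y_i)=1$ if layer $i$ sends the current pivot to the next pivot, and let $\sigma_i(y_i)=-1$ otherwise. Exactly one trajectory is on the pivot at each time. Which one it is changes precisely when $\sigma_i(y_i)=-1$.
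\end{proof}

Embedding $\{\pm1\}$ in $S_3$, we may view a stretch of consecutive safe segments as a single group product.

\subsection{Few layers matter}

\begin{lemma}\label{lem:junta}
Let $f$ be $a$-simple, let $s\ge\max\{a,6\}$ be an integer, and put $M=2^{20s}$. There is a set $J$ of at most $M^7$ layers with the following property. If $T$ is $1200s$-pseudorandom, then with probability at least $1-2/M$,
\[
|\Bias_Tf(D)-\Bias_Tf^J(D)|\le4/M\qquad\text{for all }D.
\]
\end{lemma}
\begin{proof}
\emph{Choosing $J$.} If there are at least $M$ merging segments, let $I^*$ be the suffix that begins with the left wall of the $M$-th merging segment from the end. Otherwise, let $I^*$ be the whole program. Let $f^*$ be the function obtained by running the lift on $I^*$ from a fixed state, namely the start vertex in the second case. In the first case $f^*=f\up$ whenever the composite map of $I^*$ is constant. In the second case $f^*=f\up$ always.

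Apart from walls, $I^*$ consists of at most $M$ merging segments, at most two end segments, and at most $M+1$ safe stretches. By Claim~\ref{cl:safe}, $f^*$ is a function of the values of at most $(M+2)(4a+2)$ single layers and group products, on disjoint sets of layers. Split the group products by Claim~\ref{cl:split}. The number of resulting pieces is
\[
N\le(M+2)(4a+2)(2M)^5\le M^7.
\]
Let $J$ consist of the pieces that are single layers. Every other piece is constant or saturated.

\emph{Witnesses.} Each saturated piece gets a family of $M$ witnesses, one for each of its $M$ subintervals of full range size. The witness is the set of original variables read by the key layers of that subinterval. In the first case above, we add one more family, with a witness for each of the last $M$ merging segments. It is the set of variables read by the layers in Claim~\ref{cl:merge}. Call a witness \emph{live} if it is contained in $T$.

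Each witness has at most $7a$ variables. Witnesses in one family come from disjoint sets of layers, so by normality each meets at most $7a$ others. A family therefore contains at least $M/(8a)$ pairwise disjoint witnesses. Apply Lemma~\ref{lem:tail} to these, with $d=7a$, $q=40$ and $\mu\ge M2^{-10a}\ge2^{10s}$. The probability that fewer than $2^{10s-1}$ are live is at most
\[
(1320\cdot2^{-10s})^{20}\le M^{-8}.
\]
So with probability at least $1-2/M$, every family has at least $2^{10s-1}$ live witnesses. Fix such a $T$, and put
\[
\eta=(1-2^{-7a})^{2^{10s-1}}\le\exp(-2^{3s-1})\le M^{-8}.
\]

\emph{Averaging.} Give the copies outside $T\up$ arbitrary values $D'$, and choose those in $T\up$ uniformly. The layers are now independent. By Claim~\ref{cl:merge}, each merging segment with a live witness produces a constant map with probability at least $2^{-7a}$. Hence $\Pr[f^*\ne f\up]\le\eta$.

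Next, let $I$ be a saturated piece, and let $I'$ be a subinterval with a live witness. By Claim~\ref{cl:key}, the product over $I'$ takes each value in $R(I')$ with probability at least $2^{-5a}$. Its distribution is thus a mixture that gives weight at least $2^{-5a}$ to the uniform distribution on $R(I')$. Except with probability $\eta$, some such subinterval draws from its uniform component. Conditioned on this and on the other layers, the product over $I$ is uniform on a translate of $R(I')$. This translate equals $R(I)$, since the sizes agree. So the product over $I$ is within statistical distance $\eta$ of uniform on $R(I)$, whatever $D'$ is.

The pieces are independent. It follows that $\Bias_{T\up}f\up(D')$ is within $(N+1)\eta\le2/M$ of a quantity that depends on $D'$ only through the layers in $J$. Changing $D'$ outside $J$ therefore changes it by at most $4/M$. The first item of Lemma~\ref{lem:lift} completes the proof.
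\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cheap}]
Take $J$ from Lemma~\ref{lem:junta}. Since $\E f^J=\E f$, the errors of the step on $f$ and on $f^J$ differ by at most $6\cdot2^{-20s}$. By Lemma~\ref{lem:simple}, we may apply Lemma~\ref{lem:fk} with $b=a$, $\beta=1/(250a^2)$, $N=2^{140s}$ and $k=300s$. This requires $K=O(s\log(2a))$ and bounds the error on $f^J$ by $27\cdot2^{-10s}$. The sum is at most $2^{-s}$.
\end{proof}

\section{Pseudorandom generators for width-3 programs}\label{sec:prg}

We now choose the parameters in \eqref{eq:gen} and show that the program simplifies fast enough for them.

\subsection{The generator}
Let $C$ be a large constant, and let $d_0$ be the least power of two that is at least $\max\{3b,\log n\}$. Put
\[
h=\lceil8\log n\rceil,\qquad t=\lceil\log(64\log(n)/\eps)\rceil,\qquad a_j=\lceil h/j\rceil+1.
\]
The generator performs the following independent steps.
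\begin{description}
\item[Phase 1.] For $d=d_0,d_0/2,\dots$, as long as $d\ge2\log\log n$, perform \emph{round $d$}. It consists of $49$ steps with $K=C(d+\log n\cdot\log(d+\log n))$.
\item[Phase 2.] Perform $\lceil44\log\log n\rceil+1$ steps with $K=C\log n\log\log n$.
\item[Phase 3.] For $j=1,\dots,h$, perform one step with $K=C(a_j+t)\log(2a_j)$.
\end{description}

\subsection{Simplification}
Fix a $(3,b)$-program. By Lemma~\ref{lem:normal} we may assume that it is normal.

\begin{lemma}\label{lem:phase1}
Except with probability $O(n^{-3}\log n)$, the following hold. During round $d$, every layer has at most $\max\{d,4\log n\}$ variables. After Phase 1, every layer has at most $4\log n$ variables and every load has size at most $\log^{22}n$.
\end{lemma}
\begin{proof}
We mark some layers as the rounds proceed. The invariant at the start of round $d$ is:
\begin{enumerate}
\item[(i)] every layer has at most $\max\{d,4\log n\}$ variables;
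\item[(ii)] each segment has at most $2^{10d}$ unmarked colliding layers, each with at most $d$ variables.
\end{enumerate}
It holds for $d_0$ with nothing marked. We show that a round halves $d$, except with probability $O(n^{-3})$.

\emph{The first $48$ steps.} By \eqref{eq:survive}, a set $S$ with $2\le|S|\le K$ survives these steps with probability at most $2^{-24|S|}$.

Suppose $d\ge4\log n$. The probability that some layer keeps more than $d/2$ variables is at most $n2^d2^{-12d}\le n^{-3}$. We mark nothing in this case.

Suppose $d<4\log n$, so that (i) persists automatically. Mark every unmarked colliding layer that keeps more than $d/2$ variables. Put $r=\lceil4\log(n)/d\rceil$. By normality, an unmarked colliding layer shares variables with at most $d$ others. So if $(d+1)r$ layers of one segment become marked, then $r$ of them had pairwise disjoint variables. This gives a surviving set of $rd/2$ variables, for which there are at most $(2^{10d}2^d)^r$ choices. The probability is at most $2^{-rd}\le n^{-4}$. Hence, except with probability $O(n^{-3})$, each segment receives at most $(d+1)r\le16\log n$ new marks.

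\emph{The last step.} All unmarked colliding layers now have at most $d/2$ variables. Consider a window of $2^{5d}$ successive such layers within a segment. It contains $2^{4d}$ layers with pairwise disjoint variables. For each of them, there is a conjunction of at most $d$ bits of $(T,D)$ that turns it into a wall.

Apply Lemma~\ref{lem:tail} with $\mu=2^{3d}$ and $q=2\lceil2\log(n)/d\rceil$. It requires $K=O(d+\log n)$. Since $2^d\ge\log^2n\ge33q$, the window receives no wall with probability at most $2^{-dq}\le n^{-4}$. There are at most $n$ windows. So, except with probability $n^{-3}$, each new segment has fewer than $2^{10(d/2)}$ unmarked colliding layers. This restores the invariant.

At the end $d<2\log\log n$. There are $O(\log n)$ rounds, and only $O(\log\log n)$ of them create marks. Each final segment therefore has at most $\log^{20}n+O(\log n\log\log n)$ colliding layers. Each of these has at most $4\log n$ variables.
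\end{proof}

\begin{lemma}\label{lem:harmonic}
Condition on an outcome of Phase 1 as in Lemma~\ref{lem:phase1}. For each $j\le h$, the program is $a_j$-simple just before step $j$ of Phase 3, except with probability $3n^{-3}$.
\end{lemma}
\begin{proof}
At the end of Phase 1, the sets $X_i$ and the loads form a family of at most $2n+1$ sets, each of size at most $\log^{22}n$. It suffices that no $a_j$-element subset of any of them survives.

At least $44\log\log n+j$ further steps have been taken. Each has $K\ge a_j\ge2$, because the sequence $(a_j)$ is non-increasing. By \eqref{eq:survive}, the failure probability is at most
\[
(2n+1)(\log n)^{22a_j}\,2^{-a_j(44\log\log n+j)/2}=(2n+1)2^{-a_jj/2}\le3n^{-3}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Error.}
Let $f_r$ be the program after $r$ steps. The steps are independent. So the expectation of $\E f_r$ differs from that of $\E f_{r-1}$ by at most the expected error of step $r$ on $f_{r-1}$, and an error is always at most $1$.

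In Phases 1 and 2, Corollary~\ref{cor:expensive} bounds this error by $O(n^{-3})$, provided the layers are as small as Lemma~\ref{lem:phase1} asserts. In step $j$ of Phase 3, Theorem~\ref{thm:cheap} with $s=a_j+t$ bounds it by $2^{-t}$, provided the program is $a_j$-simple. By Lemmas~\ref{lem:phase1} and~\ref{lem:harmonic}, each proviso fails with probability $O(n^{-3}\log n)$. There are $O(\log n)$ steps.

Finally, a variable survives a step with probability at most $3/4$. So no variable survives Phase 3, except with probability $n(3/4)^h\le n^{-2}$. When none survives, the last program is constant, and its value is that of $f$ on the string \eqref{eq:gen}. The total error is at most
\[
h2^{-t}+O(n^{-3}\log^2n)+n^{-2}\le\eps.
\]

\paragraph{Seed length.}
In every step $K\ge\log\log n$, so the step costs $O(K)$ bits. Phase 1 costs $O(d_0+\log n\cdot\log^2d_0)$, where $d_0=O(b+\log n)$. The second term is $O(\log n\cdot(\log\log n)^2)$ if $b\le\log^2n$, and is $O(b)$ otherwise. Phase 2 costs $O(\log n\cdot(\log\log n)^2)$.

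For Phase 3, we have $a_j\le3h/j$ and $h!\ge(h/e)^h$. Hence
\[
\sum_{j\le h}a_j\log(2a_j)=O(h\log^2h),\qquad\sum_{j\le h}\log(2a_j)\le h\log(6e).
\]
So Phase 3 costs $O(h\log^2h+ht)$. As $t=O(\log\log n+\log(1/\eps))$, the total is as claimed.

Each output bit of \eqref{eq:gen} can be computed by scanning the corresponding bits of the strings $T_j,D_j$. So the generator is log-space explicit. \qed

\subsection{Pseudorandom generators for wider programs}

\begin{proof}[Proof of Theorem~\ref{thm:wide}]
We use steps with $K=C\log n\log\log n$, where $C$ depends on $w$. By Corollary~\ref{cor:expensive}, each has error $O(n^{-3})$ on both classes.

First take one step. Suppose the program is in the second class. A colliding layer becomes a wall if a conjunction of two bits of $(T,D)$ holds. By \eqref{eq:fool}, the probability that none of $r=\lceil10\log n\rceil$ given colliding layers becomes a wall is at most
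\[
(3/4)^r+2^{r-K}=O(n^{-4}).
\]
At most three vertices are reachable after a wall. So, except with probability $O(n^{-3})$, the program is now in the first class with parameter $\ell'=O(\ell\log n)$. A program that began in the first class remains in it.

Cut the program at the sets $V_i$ with at most three reachable vertices. This gives stretches of at most $\ell'$ layers. Take $2\lceil\log\ell'\rceil+2$ further steps, and put $b=\lceil4\log n\rceil$. By \eqref{eq:survive}, some stretch keeps $b$ variables with probability at most
\[
n(\ell')^b\,2^{-b(\log\ell'+1)}\le n^{-3}.
\]
If none does, contract each stretch into one layer, delete unreachable vertices, and merge final vertices with the same output. The result is a $(3,b)$-program.

Assign the live variables by an independent copy of the generator of Theorem~\ref{thm:main}. We use error $\eps/2$, doubling $n$ by unused variables if needed. The total error is at most $\eps/2+O(n^{-3}\log n)\le\eps$. The added steps cost $O(\log n\log\log n\cdot\log(\ell\log n))$ bits.
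\end{proof}

\end{document}
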